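\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\dib}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[$L^p$ estimates on convex domains of general type]{The sharp $L^p$ range for integral solutions of $\dib$ on convex domains of general type in $\C^n$}
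\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every bounded convex domain in $\C^n$ we construct an integral solution operator for $\dib$ whose kernel, in absolute value, is bounded on $L^p$ for $1\le p<2(n-1)/(n-2)$. No smoothness or type condition is needed. The range is sharp for every $n\ge3$, even among smooth domains. It is also the exact range of $L^p$ solvability for forms with values in an arbitrary Banach space.
\\[2mm] {\it Mathematics Subject Classification}: 32W05, 32A26, 32F17, 52A20.
\\[1mm] {\it Key words and phrases}: convex domain, infinite type, $L^p$ estimate, weighted integral formula, Macbeath region.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Om$ be a bounded convex domain in $\C^n$, $n\ge2$. We assume nothing about the smoothness or the type of its boundary. Put
$$p_n=\frac{2(n-1)}{n-2}\quad(n\ge3),\qquad p_2=\infty .$$
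This paper shows that $p_n$ is the critical exponent for solving $\dib u=f$ on such domains by absolutely convergent integrals.

For $p=2$, H\"ormander's theorem \cite{Ho65} gives a solution with $\|u\|_p\le C\|f\|_p$. Estimates for all $1\le p\le\infty$ are known, among other cases, on
\begin{itemize}
\item strongly pseudoconvex domains (see \cite{He70}, \cite{Ke71});
\item convex domains of finite type (see \cite{DFF99}, \cite{Cu01}, \cite{Fi01});
\item special convex domains of infinite type, such as $\Re z_2+\varphi(|z_1|^2)<0$, under an integral condition limiting the flatness of $\varphi$ (see \cite{FLZ11}, \cite{Kh12}, \cite{HKR14}, and \cite{Ha19} for $n\geq 3$).
\end{itemize}
They can fail on smooth pseudoconvex domains \cite{Si80}, \cite{Be93}, \cite{FS93}, and for $p=\infty$ even in finite type \cite{Du26}.

Our starting point is Khanh's paper \cite{Kh12}, which estimates the absolute value of a solution kernel on model domains of infinite type. One would like to know what integral kernels give on \emph{all} convex domains. For smooth convex domains in $\C^n$ the $L^p$ question is Problem 6.3.2 of \cite{SCV95}. The closest general result is two-dimensional.

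\begin{theorem}[Polking \cite{Po91}]
On a smoothly bounded convex domain in $\C^2$, the equation $\dib u=f$ for closed $(0,1)$-forms has an integral solution operator that is bounded on $L^p$ for $1<p<\infty$.
\end{theorem}

For $n\ge3$ we know of no published estimate with $p>2$ that holds on all convex domains. Our main result is the following.

\begin{theorem}\label{t1}
Let $\Om\subset\C^n$ be a bounded convex domain and $1\le q\le n$. There is an integral operator $T$, with kernel $\cK(z,\zeta)$, such that $\dib Tf=f$ for every $\dib$-closed $(0,q)$-form $f\in L^1(\Om)$, and
$$\Big\|\int_\Om|\cK(\cdot,\zeta)|\,g(\zeta)\,d\zeta\Big\|_p\le C(n,p)\,\operatorname{diam}(\Om)\,\|g\|_p\qquad\text{for }1\le p<p_n .$$
Consequently $\dib Tf=f$ and $\|Tf\|_p\le C(n,p)\operatorname{diam}(\Om)\|f\|_p$ for closed $L^p$ forms with values in any Banach space.
\end{theorem}

No other kernel does better.

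\begin{theorem}\label{t2}
For each $n\ge3$ there is a smoothly bounded convex domain $\Om\subset\C^n$, strongly convex off one circle in its boundary, with the following properties.

(i) For $p_n\le p\le\infty$, some closed $(0,1)$-form in $L^p(\Om;\ell^1)$ has no solution in $L^p(\Om;\ell^1)$. Moreover, if a kernel $\cK$ solves $\dib$ for all closed scalar $(0,1)$-forms smooth on $\bar\Om$, then $|\cK|$ is unbounded on $L^p(\Om)$.

(ii) For $2p_n\le p\le\infty$, some closed scalar $(0,1)$-form in $L^p(\Om)$ has no solution in $L^p(\Om)$.
\end{theorem}

Theorem \ref{t1} rests on a geometric inequality. For $\zeta\in\Om$ let
$$E_\zeta=\{v\in\C^n:\ \zeta+tv\in\Om\text{ for all }t\in\C,\ |t|\le1\},$$
and write $|E_\zeta|$ for its volume.

\begin{theorem}\label{t3}
Let $1\le p<p_n$. There is $C=C(n,p)$ such that, for every bounded convex domain $\Om\subset\C^n$ and every $\lambda\ge1$, the operator
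$$A_\lambda g(z)=\int_{\{\zeta\in\Om:\ z\in\zeta+\lambda E_\zeta\}}g(\zeta)\,\frac{d\zeta}{|E_\zeta|}$$
has norm at most $C\lambda^C$ on $L^p(\Om)$.
\end{theorem}

The difficulty is of Kakeya type. Many sets $\zeta+\lambda E_\zeta$ of the same size and different orientations may pass through one point, so the covering lemmas used in finite type are not available.

\begin{example}
Theorem \ref{t1} gives $1\le p<\infty$ on every bounded convex domain in $\C^2$, $1\le p<4$ in $\C^3$, and $1\le p<3$ in $\C^4$. The boundary may have corners, contain analytic discs, or be arbitrarily flat.
\end{example}

\begin{remark}
B\'ekoll\'e and Bonami \cite{BB95} found the exponent $p_n$ for the absolute value of the Bergman kernel of the Lie ball and of the tube over the light cone. Theorem \ref{t3} says that, for $A_\lambda$, no convex domain is worse than these. The domain in Theorem \ref{t2} is modelled on the light cone. For scalar forms and $p_n\le p<2p_n$ we do not decide whether $L^p$ solutions always exist. By Theorem \ref{t2}(i), a kernel producing them would have to use cancellation.
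\end{remark}

Section 2 reduces Theorem \ref{t1} to Theorem \ref{t3}. Section 3 treats a model case, and Section 4 reduces the general case to the model at most scales. Section 5 proves Theorem \ref{t2}, and Section 6 proves a localization lemma. Unless stated otherwise, $C,c>0$ and the constants in $\lesssim$, $\approx$ depend only on $n$ and $p$.

\section{Preliminaries}

\subsection*{Local norms}
Let $\om\subset\R^N$, $N\le2n$, be a bounded convex domain. For $x\in\om$ and $y\in\bar\om$ put
$$\|v\|_x=\sup_\ell\frac{|\ell'(v)|}{\ell(x)},\qquad F(y,x)=\sup_\ell\frac{\ell(y)}{\ell(x)}\ge1 .$$
Here $\ell$ runs over the real affine functions that are positive on $\om$, and $\ell'$ is the linear part. The open unit ball of $\|\cdot\|_x$ is the Macbeath region $M_x=(\om-x)\cap(x-\om)$, and $\log F$ is the Funk distance. If $\om=\Om\subset\C^n$, then $E_x$ is the open unit ball of $|v|_x=\max_\theta\|e^{i\theta}v\|_x$.

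The definitions give
\begin{equation}\label{F1}
\begin{gathered}
F(y,x)-1\le\|y-x\|_x\le F(y,x),\qquad F(y,x)\le F(y,w)F(w,x),\\
\|v\|_x\le F(y,x)\|v\|_y,\qquad |v|_x\le F(y,x)|v|_y .
\end{gathered}
\end{equation}
Also $F(\cdot,x)$ is convex, and for $0\le t\le1$
\begin{equation}\label{F2}
\begin{gathered}
F\big((1-t)y+ty',x\big)\ge tF(y',x),\\
F\big((1-t)y+ty',(1-t)x+tx'\big)\le\max\{F(y,x),F(y',x')\}.
\end{gathered}
\end{equation}
The last line also holds for $x=y\in\partial\om$ and $t>0$, reading $F(y,x)=1$. We call $x,y$ \emph{$H$-comparable} if $F(x,y)\le H$ and $F(y,x)\le H$.

Given $z\neq\zeta$ in $\om$, let $b$ be the point where the ray from $\zeta$ through $z$ meets $\partial\om$, and put $y_t=b+t(\zeta-b)$. For $0<s<t\le1$ we have $\ell(y_s)\ge(s/t)\ell(y_t)$, with equality when $\ell(b)=0$. Hence
\begin{equation}\label{seg1}
F(y_t,y_s)=t/s,\qquad z=y_{t_0}\ \text{ with }\ t_0=1/F(\zeta,z).
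\end{equation}
In particular $F$ is unchanged when $\om$ is replaced by an affine slice. If $F(\zeta,z)\ge2$, then \eqref{F1} and \eqref{seg1} give
\begin{equation}\label{seg2}
\|y_s-y_t\|_{y_t}\le\|b-\zeta\|_\zeta\le2\|z-\zeta\|_\zeta\qquad(0\le s<t\le 1),
\end{equation}
and likewise for the norms $|\cdot|_x$.

\subsection*{Relations}
We work in two settings. In the \emph{real setting}, $[v]_x=\|v\|_x$ and $V(x)=|M_x|$. In the \emph{complex setting}, $[v]_x=|v|_x$ and $V(x)=|E_x|$.

Say that $x'$ is \emph{near} $x$ if $[x'-x]_x<1/4$. Such points are $2$-comparable. For $\cR\subset\om\times\om$ let $\cR^+$ be the open set of pairs that are near a pair of $\cR$ in both entries. Let $\|\cR\|_p$ be the norm on $L^p(\om)$ of
$$A_\cR g(z)=\int_{\{\zeta:\,(z,\zeta)\in\cR^+\}}g(\zeta)\frac{d\zeta}{V(\zeta)} .$$
This quantity is monotone and countably subadditive in $\cR$.

Let $\cR\cS$ be the set of $(z,\zeta)$ such that $(z,y)\in\cR$ and $(y,\zeta)\in\cS$ for some $y$. The integral of $dy'/V(y')$ over the points near $y$ is at least $1/C_0$, where $C_0=C_0(n)\geq 1$. Therefore
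\begin{equation}\label{prod}
\|\cR\cS\|_p\le C_0\|\cR\|_p\|\cS\|_p .
\end{equation}
Let $\cR^*$ be the union of the diagonal and all powers of $\cR$. By \eqref{prod}, $\|\cR^*\|_p\lesssim1$ whenever $C_0\|\cR\|_p\le1/2$.

For $H\ge1$ put $\cN(H)=\{(z,\zeta):[z-\zeta]_\zeta\le H,\ F(\zeta,z)\le H\}$. On $\cN(H)^+$ we have $[z-\zeta]_\zeta\lesssim H$, $[z-\zeta]_z\lesssim H^2$ and $V(z)\lesssim H^NV(\zeta)$. These bound the $L^1$ and $L^\infty$ norms, so
\begin{equation}\label{triv}
\|\cN(H)\|_p\lesssim H^{3N}\qquad(1\le p\le\infty).
\end{equation}

\subsection*{The kernel}
We use the formula of Berndtsson and Andersson \cite{BA82}. Let $Q=\sum Q_j(z,\zeta)\,d(\zeta_j-z_j)$ be smooth on $\Om\times\Om$ and holomorphic in $z$. Let $s=\sum(\bar\zeta_j-\bar z_j)\,d(\zeta_j-z_j)$. With suitable numerical constants $c_k$, put
$$\cK=e^{\sum Q_j(\zeta_j-z_j)}\sum_{k=0}^{n-1}c_k\frac{s\wedge(\dib s)^{n-1-k}\wedge(\dib Q)^k}{|\zeta-z|^{2(n-k)}} .$$
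Let $T$ be integration in $\zeta$ against the component of $\cK$ of the appropriate bidegree, with the appropriate sign. Then, for smooth compactly supported $(0,q)$-forms with $q\ge1$,
\begin{equation}\label{BA}
f=\dib Tf+T\dib f .
\end{equation}

We now choose $Q$. The norms $|\cdot|_\zeta$ are slowly varying. By \cite[Theorem 1.4.10]{Ho83} there is a locally finite smooth partition of unity $\chi_\nu\geq0$ on $\Om$, with bounded overlap, such that $\chi_\nu$ is supported in $\zeta_\nu+\frac12E_{\zeta_\nu}$ and $|d\chi_\nu(v)|\lesssim|v|_{\zeta_\nu}$.

We have $|v|_{\zeta_\nu}=\max|h'(v)|$, taken over the complex affine $h$ with $\Re h>0$ on $\Om$ and $h(\zeta_\nu)=1$. Choose $h_{\nu1},\dots,h_{\nu n}$ among these so that the determinant of their linear parts has maximal modulus. By Cramer's rule, $|v|_{\zeta_\nu}\approx\sum_j|h'_{\nu j}(v)|$. Regard $h'_{\nu j}$ as a constant $(1,0)$-form in $\zeta-z$, and set
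$$Q=\sum_\nu\chi_\nu(\zeta)\sum_{j=1}^n\frac{h'_{\nu j}}{\sqrt{1+h_{\nu j}(\zeta)}+\sqrt{1+h_{\nu j}(z)}} .$$
The exponent in $\cK$ is then $\sum_{\nu,j}\chi_\nu(\zeta)\big(\sqrt{1+h_{\nu j}(\zeta)}-\sqrt{1+h_{\nu j}(z)}\big)$. Since $\Re\sqrt{1+h}\ge(|h-1|/2)^{1/2}$ when $\Re h>0$, its real part is at most $C-c|z-\zeta|_\zeta^{1/2}$.

In $\dib Q$ only the $\chi_\nu$ are differentiated. So $\dib Q$ is a sum of boundedly many products of two covectors, each bounded by $C$ on $E_\zeta$. Let $\tau_1\le\dots\le\tau_n$ be the complex semi-axes of the John ellipsoid of $E_\zeta$. Then $|(\dib Q)^k|\lesssim(\tau_1\cdots\tau_k)^{-2}$. If $B_r$ is the Euclidean ball of radius $r$ about $0$, then $|E_\zeta\cap B_r|\lesssim(\tau_1\cdots\tau_k)^2r^{2(n-k)}$ for each $k$. Hence
\begin{equation}\label{ker}
|\cK(z,\zeta)|\lesssim\frac{|z-\zeta|\,\exp\big(-c|z-\zeta|_\zeta^{1/2}\big)}{|E_\zeta\cap B_{|z-\zeta|}|}.
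\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}, assuming Theorem \ref{t3}]
Fix a dyadic $r\le2\operatorname{diam}\Om$ and consider the part of $\cK$ where $r/2<|z-\zeta|\le r$. Tile $\C^n$ by cubes $\Gamma$ of diameter $r$. Let $\Om_\Gamma$ be the intersection of $\Om$ with the ball of radius $2r$ concentric with $\Gamma$.

For $\zeta\in\Gamma\cap\Om$, the set $E_\zeta$ formed in $\Om_\Gamma$ lies between $E_\zeta\cap B_r$ and $E_\zeta\cap B_{2r}$. By \eqref{ker}, for such $\zeta$ our part of $|\cK|$ is dominated by the kernel of $Cr\sum_{m\ge0}\exp(-c2^{m/2})A_{2^m}$, formed in the convex domain $\Om_\Gamma$. By Theorem \ref{t3} this operator has norm $\lesssim r$. The $\Om_\Gamma$ have bounded overlap, so summing over $\Gamma$ and $r$ proves the estimate.

Let $f\in L^1$ be closed, and let $d(\zeta)$ be the distance to $\partial\Om$. Take $\theta_\eps\in C_c^\infty(\Om)$ with values in $[0,1]$, equal to $1$ where $d\ge\eps$, and with $|\nabla\theta_\eps|\lesssim1/\eps$. By mollification, \eqref{BA} applies to $\theta_\eps f$.

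We have $|z-\zeta|_\zeta\ge d(z)/d(\zeta)-1$ and $E_\zeta\supset B_{d(\zeta)}$. So for $z$ in a compact set, \eqref{ker} vanishes to infinite order as $d(\zeta)\to0$. Thus $T(\dib\theta_\eps\wedge f)\to0$ locally uniformly, and $f=\dib Tf$. The Banach-valued identity follows by applying linear functionals.
\end{proof}

\section{Estimates on convex domains in $\R^k\times\C^l$}

In this section $\om\subset\R^k\times\C^l$ is a bounded convex domain, $k+l\le n$, $N=k+2l$ and $2\le p<p_n$. We use the real setting.

Call $x\in\om$ \emph{$\Lambda$-round} if the projection $M''_x$ of $M_x$ to $\C^l$ satisfies $e^{i\theta}M''_x\subset\Lambda M''_x$ for all $\theta$. A point that is $H$-comparable to a $\Lambda$-round point is $H^2\Lambda$-round. Let $\cR(\Lambda)$ be the set of $(z,\zeta)$ such that $F(z,\zeta)\le\Lambda$ and every point of the segment $[z,\zeta]$ is $\Lambda$-round.

\begin{proposition}\label{model}
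For $\Lambda\ge2$ we have $\|\cR(\Lambda)\|_p\le C\Lambda^C$.
\end{proposition}

We shall cut segments into steps of small norm. Three tools are needed.

The first is a self-concordant barrier \cite[Theorems 2.1.1 and 2.5.1, Proposition 2.3.2]{NN94}. This is a convex $C^3$ function $\phi$ on $\om$ such that, with constants depending only on $N$,
\begin{equation}\label{bar}
\phi''(x)[v,v]\approx\|v\|_x^2,\qquad \nabla\phi(x)\cdot(y-x)\le C\qquad(x,y\in\om).
\end{equation}
It follows that $|\nabla\phi(x)\cdot v|\lesssim\|v\|_x$ and $\det\phi''\approx V^{-2}$.

The second uses triangular coordinates in the manner of Knothe \cite{Kn57}.

\begin{lemma}\label{knothe}
Let $K\subset\R^m$ be a bounded convex domain. For $z\in K$ let $\delta_j(z)$ be the length of the interval
$$I_j(z)=\{y_j:\ y\in K,\ y_i=z_i\text{ for }i>j\}.$$
Then $dz/\prod_j\delta_j(z)$ is a probability measure on $K$. For $\rho>0$, the set of $z$ such that $\ell(z)\le\rho^{-1}\sup_K\ell$ for some affine $\ell>0$ on $K$ has probability at most $C_m\rho^{-1}\log^m(2+\rho)$.
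\end{lemma}

\begin{proof}
The interval $I_j(z)$ depends only on $z_{j+1},\dots,z_m$. So the relative positions $u_j\in(0,1)$ of $z_j$ in $I_j(z)$ are independent and uniformly distributed.

The supremum of $\ell$ on $\{y\in K:y_i=z_i,\ i\ge j\}$ is a positive concave function of $z_j\in I_j$. It is therefore at least $\min(u_j,1-u_j)$ times its supremum over $z_j$. Hence $\ell(z)\ge\sup_K\ell\cdot\prod_j\min(u_j,1-u_j)$, and the bound follows.
\end{proof}

The third says that a planar set has few corners.

\begin{lemma}\label{corner}
Let $D\subset\R^2$, $r>0$ and $H\ge1$. Consider the points $x\in D$ for which some disc $\Delta\subset B_{Hr}$ of radius $r$ satisfies
$$\sigma\cdot(y-x)\ge-1\qquad\text{for all }\sigma\in\Delta,\ y\in D .$$
These points lie in a set of area $\lesssim H^2r^{-2}$.
\end{lemma}

\begin{proof}
Each such $\Delta$ contains one of $CH^2$ fixed discs of radius $r/2$. If $x$ and $x'$ correspond to the same fixed disc, then $|\sigma\cdot(x-x')|\le1$ on that disc. So $|x-x'|\le2/r$.
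\end{proof}

We now define the steps. Let $R,\beta\ge4$ and put $K_\zeta=\{y\in\om:F(y,\zeta)<2\beta\}$. This is a convex domain inside $\zeta+2\beta M_\zeta$. It contains $z+M_z$ whenever $F(z,\zeta)\le\beta$. If $l\ge1$, let $a$ be the last complex coordinate, and put
$$\tau(x)=\sup_{v\in M_x}|a(x+v)-a(x)|,\qquad D_\zeta=a(K_\zeta).$$
If $x$ is $\Lambda$-round, then $a(x+M_x)$ contains the open disc of radius $\tau(x)/\Lambda$ about $a(x)$.

A pair $(z,\zeta)$ is \emph{$(R,\beta)$-good} if it satisfies (G1) and, when $l\ge1$, also (G2) and at least one of (G3), (G4).
\begin{itemize}
\item[(G1)] $F(z,\zeta)\le\beta$ and $R/\beta\le F(\zeta,z)\le\beta R$.
\item[(G2)] $z$ and $\zeta$ are $\beta$-round, and $\tau(\zeta)\ge R\tau(z)/\beta$.
\item[(G3)] If both points $a(z)\pm\sigma$ lie in $D_\zeta$, then $|\sigma|\le\beta\tau(z)$.
\item[(G4)] $\operatorname{dist}(a(z),\partial D_\zeta)\le\beta\tau(z)$, and some $w\in K_\zeta$ has $a(w)=a(z)$ and $F(w,z)\ge R/\beta$.
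\end{itemize}
Note that (G1) gives $\tau(\zeta)\le\beta R\tau(z)$.

\begin{lemma}\label{step}
There is $\gamma=\gamma(n,p)>0$ with the following property. If all pairs of $\cG^+$ are $(R,\beta)$-good, then $\|\cG\|_p\le C(\beta\log R)^CR^{-\gamma}$.
\end{lemma}

\begin{proof}
Write $X\preceq Y$ for $X\le C(\beta\log R)^CY$. Let $\nu=1$ if $l=0$, and $\nu=2$ if $l\ge1$. We prove
\begin{equation}\label{two}
\|\cG\|_\infty\preceq R^{\nu(n-2)/2},\qquad\|\cG\|_2^2\preceq R^{-\nu}.
\end{equation}
Interpolation then gives $\|\cG\|_p^p\preceq R^{-\nu(1-(n-2)(p-2)/2)}$. The exponent is negative exactly when $p<p_n$.

\smallskip
\emph{The $L^\infty$ bound.} We adapt the classical device of counting caps of a convex body by position plus normal; compare \cite{Du74}. Fix $z$, and take real affine coordinates in which $z=0$ and $|v|\approx\|v\|_z$. For $(z,\zeta)\in\cG^+$ let $r_j^{-2}$ be the eigenvalues of $\phi''(\zeta)$, with $r_1\ge\dots\ge r_N$.

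By (G1) and \eqref{F1} we have $1\preceq r_N\le r_1\preceq R$ and $|\zeta|\preceq R$. Moreover $r_1\succeq R$, because $\|\zeta-z\|_\zeta\le\beta$ and $\|\zeta-z\|_z\ge R/\beta-1$.

If $l\ge1$, then $r_2\succeq R$ too. Indeed, $a(\zeta+M_\zeta)$ lies within $Cr_2\tau(z)$ of a real line, and by (G2) it contains a disc of radius $R\tau(z)/\beta^2$.

If $k=0$, then $r_{N-1}\preceq r_N$. Indeed, let $\eta$ be a unit functional with $|\eta|\lesssim r_N$ on $M_\zeta$. By roundness, each functional $\eta(e^{i\theta}\,\cdot)$ has norm $\succeq1$ and is $\preceq r_N$ on $M_\zeta$. Their multiples fill a plane, so the min--max principle applies.

Now restrict to the $\zeta$ with $h\le r_N<2h$, where $h$ is one of $\preceq1$ dyadic numbers. The map $\zeta\mapsto\zeta/R+h\nabla\phi(\zeta)$ is the gradient of a strictly convex function, so it is injective. Its values on our set have length $\preceq1$. Its Jacobian is
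$$\prod_j\Big(\frac1R+\frac h{r_j^2}\Big)\approx\frac1{V(\zeta)}\prod_j\Big(\frac{r_j}R+\frac h{r_j}\Big).$$
Each factor of the last product is $\succeq R^{-1/2}$. It is $\succeq1$ for $j=1$ and $j=N$, for $j=2$ if $l\ge1$, and for $j=N-1$ if $k=0$. Since $k+l\le n$, at most $\nu(n-2)$ indices remain. Thus $\int d\zeta/V(\zeta)\preceq R^{\nu(n-2)/2}$.

\smallskip
\emph{The $L^2$ bound.} Return to the original coordinates. If $l=0$, let $m=N$ and let $\delta_j$ be the lengths of Lemma \ref{knothe} for the point $z\in K_\zeta$. If $l\ge1$, let $m=N-2$ and use the slice $K_\zeta\cap\{a=a(z)\}$ in place of $K_\zeta$. Put
$$J(z,\zeta)=\tau(\zeta)^2\,\delta_1\cdots\delta_m ,$$
omitting $\tau(\zeta)^2$ when $l=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{schur}
\|\cG\|_2^2\le\Big(\sup_\zeta\int\frac{dz}{J}\Big)\Big(\sup_z\int\frac{J\,d\zeta}{V(\zeta)^2}\Big),
\end{equation}
where both integrals run over $(z,\zeta)\in\cG^+$.

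We show that the first factor is $\preceq R^{-\nu}$. For $l=0$ this follows from Lemma \ref{knothe} and (G1). For $l\ge1$ we integrate first over the slices and then over $a(z)$.

Under (G4), the point $a(z)$ is within $\beta^2\tau(\zeta)/R$ of the boundary of a convex set of diameter at most $4\beta\tau(\zeta)$. It is thus confined to area $\preceq\tau(\zeta)^2/R$. Lemma \ref{knothe} gives a further factor $\preceq1/R$ in each slice.

Under (G3), consider the convex set
$$\{\sigma:\ \sigma\cdot(y-a(z))\ge-1\text{ for all }y\in D_\zeta\}.$$
It lies in a disc of radius $\preceq R/\tau(\zeta)$ about $0$, because $D_\zeta\supset a(z+M_z)$. Put $s=2\beta^2\tau(\zeta)/R$. For each unit vector $u$, one of the points $a(z)\pm su$ is outside $D_\zeta$. Separating it from $D_\zeta$ shows that our set, which contains $0$, has width at least $1/s$ in direction $u$. So it contains a disc of radius $c/s$. Lemma \ref{corner} confines $a(z)$ to area $\preceq\tau(\zeta)^2/R^2$, and each slice has probability at most $1$. This proves the bound for the first factor.

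It remains to show that the second factor in \eqref{schur} is $\preceq1$. Fix $z$ and change variables to $\xi=-\nabla\phi(\zeta)$, so that $d\zeta/V(\zeta)^2\approx d\xi$. By \eqref{bar} there is $\beta'=C\beta$ such that $\xi$ lies in
$$P=\{\xi':\ \xi'\cdot(y-z)\ge-\beta'\text{ for all }y\in\om\},$$
and $\xi\cdot(y-z)\le\beta'$ for $y\in K_\zeta$. Therefore
\begin{equation}\label{mono}
(\xi'-\xi)\cdot(y-z)\ge-2\beta'\qquad(\xi'\in P,\ y\in K_\zeta).
\end{equation}

For $j\le m$ let $I'_j=\{\xi'_j:\xi'\in P,\ \xi'_i=\xi_i\text{ for }i<j\}$. Let $d_j$ be the distance from $\xi_j$ to the nearer end of this interval. Choose $y\in K_\zeta$ with $y-z\in\R^j\times\{0\}$ and $|y_j-z_j|\ge\delta_j/3$. Then \eqref{mono} gives $\delta_j\le6\beta'/d_j$.

Put $e_j=\sup\{v_j:v\in M_z\cap(\R^j\times\{0\})\}$. Since $K_\zeta\subset z+2\beta^2RM_z$, we have $\delta_j\le4\beta^2Re_j$. Since $|\xi'\cdot v|\le\beta'$ for $\xi'\in P$ and $v\in M_z$, we have $|I'_j|\le2\beta'/e_j$. So $\delta_j$ is bounded by a function of $\xi_1,\dots,\xi_j$ alone, and this function satisfies
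\begin{equation}\label{fib}
\int_{I'_j}\min\{6\beta'/d_j,\ 4\beta^2Re_j\}\,d\xi_j\preceq1 .
\end{equation}

If $l\ge1$, fix $\xi_1,\dots,\xi_m$ and apply Lemma \ref{corner} to the planar fibre of $P$ over this point. By \eqref{mono} we may use $\sigma=(a(y)-a(z))/(2\beta')$ with $y\in\zeta+M_\zeta$. These $\sigma$ have length $\preceq R\tau(z)$ and cover a disc of radius $\succeq R\tau(z)$. So $(\xi_{N-1},\xi_N)$ is confined to area $\preceq(R\tau(z))^{-2}$, which cancels the factor $\tau(\zeta)^2$ in $J$.

Integrating in $\xi_m,\dots,\xi_1$, in this order, and using \eqref{fib}, we get $\int J\,d\xi\preceq1$. This proves \eqref{two}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Let $\cG(R)$ be the set of pairs all of whose near pairs are $(R,R^\eps)$-good. By Lemma \ref{step} we can fix $\eps\in(0,\frac1{10})$ and $R_*$ so that $C_0\|\cG(R)\|_p\le1/4$ for $R\ge R_*$. Put
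$$R_0=\max\{R_*,(16\Lambda)^{2/\eps}\},\qquad R_1=R_0^{2/\eps},$$
and let $\cG=\cG(R_0)\cup\cG(R_1)$ and $\cN=\cN(R_1)$. Then $\|\cG^*\|_p\lesssim1$ and $\|\cN\|_p\le C\Lambda^C$.

Let $(z,\zeta)\in\cR(\Lambda)$. If $F(\zeta,z)<2$, the pair lies in $\cN$. Otherwise we use the points $y_t$ of \eqref{seg1}. By \eqref{seg2}, $F(y_s,y_t)\le3\Lambda$ for $0\le s<t\le1$.

We argue by induction on $l$. If $l=0$, each pair $(y_{t/R_0},y_t)$ lies in $\cG(R_0)$. So $\cR(\Lambda)\subset\cN\cG^*$, and we are done. (For $N=0$ the operator is the identity on a point.)

Let $l\ge1$. Put $\Lambda_1=R_0^5$, and let $\cS$ be the set of pairs in $\cR(\Lambda_1)$ whose entries have the same value of $a$. We prove
\begin{equation}\label{fact}
\|\cS\|_p\le C\Lambda^C,\qquad\cR(\Lambda)\subset\cS\,(\cN\cG^*)^{\lceil8/\eps^2\rceil+3}.
\end{equation}
By \eqref{prod}, this suffices.

\smallskip
\emph{The norm of $\cS$.} Let $(z',\zeta')$ be near $(x,y)\in\cS$. The point $2z'-x$ lies in $x+M_x$. Let $y'$ be the midpoint of this point and $y$. Then $a(y')=a(z')$, $F(y,y')\le2$ and $F(y',y)\le2\Lambda_1$. By \eqref{F2}, the segment $[z',y']$ is pointwise $2\Lambda_1$-comparable to $[x,y]$.

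Roundness passes to the slice $\om'=\om\cap\{a=a(z')\}$, a convex domain in $\R^k\times\C^{l-1}$. So $(z',y')$ belongs to the relation $\cR'=\cR(4\Lambda_1^3)$ of $\om'$. Each $y''\in\om'$ near $y'$ has $(z',y'')\in\cR'^+$ and $(y'',\zeta')\in\cN(8\Lambda_1)$. Hence, for $g\ge0$,
$$A_\cS g\le C\,A_{\cR'}\big((A_{\cN(8\Lambda_1)}g)|_{\om'}\big)\qquad\text{on }\om'.$$
The induction hypothesis, Fubini's theorem and \eqref{triv} give the first half of \eqref{fact}.

\smallskip
\emph{The factorization.} If $a(z)=a(\zeta)$, the pair lies in $\cS$. Otherwise, compose $a$ with a complex affine map so that $a(y_t)=t$. This does not affect (G2)--(G4). By \eqref{seg2},
\begin{equation}\label{taulow}
\tau(y_t)\ge t/(2\Lambda).
\end{equation}
With $\inf\emptyset=\infty$, define
\begin{align*}
H_0(t)&=\inf\{F(w,y_t):\ w\in\om,\ a(w)=-t\},\\
H_1(t)&=\inf\{\max_\pm F(w_\pm,y_t):\ w_\pm\in\om,\ a(w_\pm)=t(1\pm\sigma),\ |\sigma|\ge R_0\}.
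\end{align*}
Both functions are nondecreasing in $t$: contract the competitors towards $b$ and use \eqref{F2}. We consider three cases, always with $t\ge t_0$.

\smallskip
\emph{Case 1: $tR_1\le1$ and $H_1(t)>R_1^2$. Then $(y_t,y_{tR_1})\in\cG(R_1)$.}

Here $\beta=R_0^2$. Let $(z',\zeta')$ be a near pair. Testing $H_1(t)$ with $y_t\pm v$, $v\in M_{y_t}$, gives $\tau(y_t)\le R_0t$. Together with \eqref{seg1} and \eqref{taulow}, this gives (G1) and (G2).

Suppose $w_\pm\in K_{\zeta'}$ and $a(w_\pm)=a(z')\pm\sigma$. The midpoints of $w_\pm$ and $2y_t-z'$ have $a=t\pm\sigma/2$ and $F(\cdot,y_t)\le4\beta R_1\le R_1^2$. So $|\sigma|<2R_0t\le8\Lambda R_0\tau(z')\le\beta\tau(z')$. This is (G3).

\smallskip
\emph{Case 2: $tR_0\le1$, $H_0(t)>R_0^2$ and $H_1(tR_0)\le R_0^{\eps/2}H_1(t)<\infty$. Then $(y_t,y_{tR_0})\in\cG(R_0)$.}

Write $R=R_0$, $\beta=R^\eps\ge256\Lambda^2$, $x=y_t$ and $x^*=y_{tR}$. Let $(z',\zeta')$ be near $(x,x^*)$. Since $H_0(tR)\geq H_0(t)>2$, roundness gives $\tau(x)\le2\Lambda t$ and $\tau(x^*)\le2\Lambda tR$. So (G1) and (G2) hold.

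On $K_{\zeta'}$ we have $F(\cdot,x)\le4\beta R\le R^2$. Hence $-t\notin D_{\zeta'}$, and
$$\operatorname{dist}(a(z'),\partial D_{\zeta'})\le2t+\tau(x)\le\beta\tau(z').$$

It remains to find the point $w$ of (G4). Put $H=H_1(tR)$. The bound on $\tau(x^*)$ and \eqref{F1} give $H\ge R/(2\Lambda)$. Choose competitors $w_\pm$ for $H_1(tR)$ with $F(w_\pm,x^*)\le2H$. The points $b+(w_\pm-b)/R$ compete for $H_1(t)$. By \eqref{F2} and convexity, their midpoint $w'$ has $a(w')=t$ and
$$F(w',x)\ge\tfrac12HR^{-\eps/2},\qquad F(w',x^*)\le3\Lambda+2H/R\le8\Lambda^2H/R .$$
Let $\theta=R/(2\Lambda H)\le1$ and $w''=(1-\theta)x+\theta w'$. Then
$$F(w'',x)\ge R^{1-\eps/2}/(4\Lambda),\qquad F(w'',x^*)\le7\Lambda .$$
Finally, let $w$ be the midpoint of $w''$ and $2z'-x$. It satisfies $a(w)=a(z')$, $F(w,\zeta')\le14\Lambda$ and $F(w,z')\ge R^{1-\eps/2}/(16\Lambda)\ge R/\beta$. This is (G4).

\smallskip
\emph{Case 3: $H_0(t)\le R_0^2$. Then $(z,y_t)\in\cS\cN$.}

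Choose $w$ with $a(w)=-t$ and $F(w,y_t)\le2R_0^2$. Put $y=(1-\theta)w+\theta y_t$ with $\theta=\frac12(1+t_0/t)$. Then $a(y)=a(z)$, and $y$ is $2R_0^2$-comparable to $y_t$. By \eqref{F2}, $[z,y]$ is pointwise $2R_0^2$-comparable to $[z,y_t]$. So $(z,y)\in\cS$ and $(y,y_t)\in\cN$.

\smallskip
Now descend from $t=1$ to $t=t_0$. Divide $t$ by $R_1$ as long as Case 1 applies to the new value. One more step, of ratio at most $R_1$, reaches either $t_0$ or a value with $H_1\le R_1^2$.

From there, divide $t$ by $R_0$ as long as the new value is at least $t_0$ and has $H_0>R_0^2$. On this stretch $H_1$ is monotone and $1\le H_1\le R_0^{4/\eps}$. So Case 2 applies to all but at most $8/\eps^2$ of these steps. One more step, of ratio at most $R_0$, reaches $t_0$ or Case 3.

All the exceptional steps lie in $\cN$. This proves \eqref{fact}.
\end{proof}

\section{Estimates on convex domains in $\C^n$}

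We return to $\Om\subset\C^n$ and the complex setting. Theorem \ref{t3} is immediate for $p=1$, so let $1<p<p_n$.

The set $M_y$ may be much longer than $E_y$ in some directions. We measure this by
$$L_j(y)=\max_{\dim_\R X=j}\ \min_{0\ne v\in X}\frac{|v|_y}{\|v\|_y},\qquad L_1\ge\dots\ge L_{2n}\ge1 .$$
By \eqref{F1},
\begin{equation}\label{Lip}
L_j(y)\le F(y,y')F(y',y)\,L_j(y').
\end{equation}

Let $\kappa_0\geq1$ be the constant of Lemma \ref{loc}, and put $\kappa=10\kappa_0+2$. Given $\eps\in(0,1)$, call $y$ \emph{$R$-regular} if no $L_j(y)$ lies in $(R^\eps,R^\kappa)$. Let $\cH(R)$ be the set of $(z,\zeta)$ such that $|z-\zeta|_\zeta\le2\lambda$, $F(\zeta,z)=R$, and all points of $[z,\zeta]$ are $R$-regular.

Around a regular point the domain is almost translation invariant along a totally real subspace. The quotient by this subspace is a domain of the kind treated in Section 3.

\begin{lemma}\label{reg}
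There are $\eps,\gamma>0$, depending only on $n$ and $p$, such that $\|\cH(R)\|_p\le R^{-\gamma}$ for all $R\ge C\lambda^C$.
\end{lemma}

\begin{proof}
Fix $r$ with $\max(p,2)<r<p_n$. Assume that $R^\eps\ge C\lambda$ with $C$ large, and write $\cH=\cH(R)$. We prove
\begin{equation}\label{Hest}
\|\cH\|_1\le CR^{C\eps-1},\qquad\|\cH\|_r\le CR^{C\eps},
\end{equation}
with $C$ independent of $\eps$. The lemma follows by interpolating and taking $\eps$ small.

On $\cH^+$ we have $|z-\zeta|_\zeta\le C\lambda$ and $R/4\le F(\zeta,z)\le4R$. Fix $\zeta$ and let $K=\Om\cap(\zeta+C\lambda E_\zeta)$. Points $z$ of $\zeta+(1-5/R)(K-\zeta)$ have $F(\zeta,z)\le R/5$. So the admissible $z$ fill a volume $\lesssim|K|/R$. This is the first bound.

For the second bound, note that $\cH^+\subset\cN(R^2)$. By Lemma \ref{loc} we may restrict the kernel to $U\times U$, where $U\times U\subset\cN(H)$ and $H=R^{2\kappa_0}$. Let $Y$ be the union of the segments $[z,\zeta]$ with $(z,\zeta)\in\cH^+\cap(U\times U)$. Fix an endpoint $y_*$ of one of them, and put $\Lambda=4R^\eps$.

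Each $y\in Y$ is $H$-comparable to $y_*$ and has $|y-y_*|_{y_*}\le H$. It is also $2$-comparable to an $R$-regular point, so no $L_j(y)$ lies in $(\Lambda,R^\kappa/4)$.

Let $k$ be the number of $j$ with $L_j(y_*)>\Lambda$. Let $X$ be a subspace realizing $L_k(y_*)$, with $X=\{0\}$ if $k=0$. Put $\eta=4H^{-3}R^{-2}$. By \eqref{F1},
\begin{equation}\label{flat}
\|x\|_y\le\eta|x|_y\qquad(x\in X,\ y\in Y).
\end{equation}
Hence $X$ contains no complex line, and $k\le n$. By \eqref{Lip}, $L_{k+1}(y)\le H^2\Lambda<R^\kappa/4$ on $Y$. So in fact $L_{k+1}\le\Lambda$ on $Y$.

After a complex linear change of variables, $X=\R^k\times\{0\}$. Let
$$\pi(z)=(\Im z_1,\dots,\Im z_k,z_{k+1},\dots,z_n)\in\R^k\times\C^{n-k}.$$
Put $\Om'=\{w\in\Om:|w-y_*|_{y_*}<2H\}$ and $\om=\pi(\Om')$. We claim that the Macbeath regions of $\om$ satisfy
\begin{equation}\label{quot}
\pi(E_y)\subset M_{\pi y}\subset6\Lambda\,\pi(E_y)\qquad(y\in Y).
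\end{equation}

The first inclusion holds because $y+E_y\subset\Om'$. For the second, let $0\neq\bar v\in M_{\pi y}$. There are $v\in\pi^{-1}(\bar v)$ and $x\in X$ with $y+v\in\Om'$ and $y-v+x\in\Om'$. Then $|v|_y\le3H^2$ and $|x|_y\le6H^2$. By \eqref{flat}, $y-x\in\Om$. Taking a midpoint gives $y-v/2\in\Om$, so $\|v\|_y\le2$.

As $L_{k+1}(y)\le\Lambda$, the space $X+\R v$ contains some $u\ne0$ with $|u|_y\le\Lambda\|u\|_y$. By \eqref{flat}, $u\notin X$, so we may assume $u-v\in X$. Then
$$|u|_y\le\Lambda\big(2+\eta|u|_y+3\eta H^2\big).$$
This gives $|u|_y<6\Lambda$ and proves \eqref{quot}.

The sets $E_y$ are circled. So \eqref{quot} shows that the points of $\pi(Y)$ are $6\Lambda$-round, and that $\pi$ maps our pairs into $\cR(6\Lambda)$.

By \eqref{flat}, points of $Y$ in one fibre of $\pi$ are $2$-comparable. Fix two fibres $\pi^{-1}(\bar z)$ and $\pi^{-1}(\bar\zeta)$, and let $E=E_\zeta$ for one $\zeta\in Y$ over $\bar\zeta$. Between these fibres our kernel is at most $C|E|^{-1}\mathbf 1_{C\lambda E}(z-\zeta)$. The central section of a symmetric convex body is the largest, and $|E|\approx|E\cap X|\,|\pi(E)|$. So, by Young's inequality, the $L^r$ norm from one fibre to the other is at most
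$$C\lambda^k\frac{|E\cap X|}{|E|}\le\frac{C\lambda^k}{|\pi(E)|}\le\frac{C\Lambda^C}{|M_{\bar\zeta}|}.$$
By Minkowski's inequality, the restricted operator has norm at most $C\Lambda^C\|\cR(6\Lambda)\|_r$. Proposition \ref{model} now gives \eqref{Hest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Take $\eps,\gamma$ from Lemma \ref{reg}, and let $I$ be an integer to be fixed below. Let $R_1=C\lambda^C$ be large, and put $R_{i+1}=R_i^{2(\kappa+1)/\eps}$ for $i<I$. The intervals $J_i=(R_i^{\eps/2},R_i^{\kappa+1})$ are disjoint.

Let $|z-\zeta|_\zeta<\lambda$. If $F(\zeta,z)<2$, the pair lies in $\cN(R_1)$. Otherwise parametrize the segment by $y(s)=y_{e^{-s}}$, $0\le s\le S=\log F(\zeta,z)$. Let $Z_i$ be the set of $s$ for which some $L_j(y(s))$ lies in $J_i$. Each $s$ belongs to at most $2n$ of the $Z_i$. So $|Z_i|\le2nS/I$ for some $i$.

Write $R=R_i$. Cut $[0,S]$ into $m$ intervals of length $\log R$ and a shorter remainder. By \eqref{seg2} all the resulting steps lie in $\cN(R)$, and $\|\cN(R)\|_p\le R^{7n}$ by \eqref{triv}.

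A full step lies in $\cH(R)$ unless it contains a point that is not $R$-regular. By \eqref{Lip}, $L_j$ changes by a factor at most $3\lambda e^{|s-s'|}$ between $y(s)$ and $y(s')$. We may assume $3\lambda\le R^{\eps/4}$. So an exceptional step contains an interval of length $\frac\eps4\log R$ inside $Z_i$. The number $m'$ of exceptional steps therefore satisfies
$$m'\le\frac{8n}{I\eps}(m+1).$$
Fix $I=I(n,p)$ so large that $(7n+\gamma)m'\le\gamma(m+1)/2$.

There are at most $2^m$ patterns of exceptional steps. By \eqref{prod} and Lemma \ref{reg},
$$\|A_\lambda\|_{L^p\to L^p}\le\sum_{i=1}^I\sum_{m\ge0}(2C_0)^mR_i^{\,7n-\gamma m+\gamma(m+1)/2}.$$
If $R_1^{\gamma/2}\ge4C_0$, the right side is at most $CR_I^{\,C}\le C\lambda^C$.
\end{proof}

\section{Failure of the estimates on $\Om=\{|w|^2+\Phi(\Im z)+\sigma(|z|^2)<1\}$}

Let $d=n-1\ge2$, so that $p_n=2d/(d-1)$. Write $z=x+iy\in\C^d$, and let $G=\{|x|<4,\ |y|<4\}$. We treat both parts of Theorem \ref{t2} together. The index $s=1$ refers to $\ell^1$-valued forms and $s=2$ to scalar forms.

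\begin{lemma}\label{cone}
For large $R$ there are smooth closed $(0,1)$-forms $f_R$ on $\C^d$, with finitely many components if $s=1$, such that $\|f_R(z)\|\lesssim e^{R|y|}$ and
$$\inf\Big\{\int_G\big(\|u\|e^{-R|y|}\big)^{sp_n}:\ \dib u=f_R\text{ on }G\Big\}\longrightarrow\infty\qquad(R\to\infty).$$
\end{lemma}

\begin{proof}
Take a maximal $R^{-1/2}$-separated set of unit vectors $\theta\in\R^d$. It has $\mu\approx R^{(d-1)/2}$ elements. Fix $\chi\in C^\infty(\C)$ equal to $1/(\lambda-i)$ for $|\lambda-i|\ge1/4$, and put
$$f_\theta=\dib\big(\chi(\theta\cdot z)\,e^{-iR\theta\cdot z}\big).$$
Let $f_R=(f_\theta)_\theta$ if $s=1$, and $f_R=\sum f_\theta$ if $s=2$. On the support of $f_\theta$ we have $|y|\ge3/4$. Also $|y|-\theta\cdot y=\frac12|y|\,\big|\theta-y/|y|\big|^2$. Hence $\sum|f_\theta|\lesssim e^{R|y|}$.

Suppose that, for arbitrarily large $R$, some solution $u$ has integral at most $A$. For the rest of this proof, constants may depend on $A$ but not on $R$. Put
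$$g(y)=e^{-R|y|}\Big(\int_{|x|<4}\|u(x+iy)\|^sdx\Big)^{1/s},\qquad\text{so that}\quad\int_{|y|<4}g^{sp_n}\lesssim1 .$$

Let $u_\theta$ be the $\theta$-component of $u$ if $s=1$, and $u$ itself if $s=2$. Fix a smooth $\eta\ge0$ of integral $1$, supported in $\{x'\in\R^d:|x'|<1/10\}$. Define
\begin{gather*}
U_\theta(z)=\int u_\theta(z+x')\,e^{iR\theta\cdot(z+x')}\eta(x')\,dx',\qquad g_\theta(y)=\sup_{|x|\le3}|U_\theta(x+iy)|,\\
Y_\theta=\{t\theta+y':\ 0<t<3,\ y'\perp\theta,\ |y'|<2(t/R)^{1/2}\}.
\end{gather*}
On $Y_\theta$ we have $R(|y|-\theta\cdot y)\le2$. Therefore
\begin{equation}\label{bessel}
\sum_{\theta:\,y\in Y_\theta}g_\theta(y)^s\lesssim g(y)^s .
\end{equation}
For $s=1$ this is immediate. For $s=2$ it is Bessel's inequality. Indeed, for any points $x_\theta$, the Gram matrix of the functions $e^{iR\theta\cdot x}\eta(x-x_\theta)$ has off-diagonal entries $O(R^{-\infty})$, because the frequencies are $R^{1/2}$-separated.

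The same separation shows that, for $y\in Y_\theta$,
$$U_\theta(z)=\tilde\chi(\theta\cdot z)+h_\theta(z)+O(1/R),$$
where $h_\theta$ is holomorphic and $\tilde\chi(\lambda)=\int\chi(\lambda+\theta\cdot x')\eta(x')dx'$. The function $\tilde\chi$ is bounded, and holomorphic for $|\lambda-i|>2/5$. Its integral around $|\lambda-i|=3/4$ is $2\pi i$.

By \eqref{bessel}, at least half of the $\theta$ satisfy $\int_{Y_\theta}g_\theta^s\lesssim1/\mu$. We claim that, for these $\theta$,
\begin{equation}\label{low}
g_\theta(t\theta+y')\gtrsim1\qquad\text{if }\ 0<t\le1/10,\ \ y'\perp\theta,\ \ |y'|\le(t/R)^{1/2}.
\end{equation}

Consider $\Gamma(\lambda)=\tilde\chi(\lambda)+h_\theta(\lambda\theta+iy')$ on the rectangle $|\Re\lambda|\le2$, $t\le\Im\lambda\le2$. Take the polydisc about $\lambda\theta+iy'$ with radius $\frac14\Im\lambda$ in direction $\theta$ and radii $c(\Im\lambda/R)^{1/2}$ in the orthogonal directions. It lies in $\{|x|\le3,\ y\in Y_\theta\}$, where $|h_\theta|\le C+g_\theta(y)$. The mean value inequality gives
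$$|\Gamma(\lambda)|^s\lesssim1+\mu^{-1}(\Im\lambda)^{-1}(R/\Im\lambda)^{(d-1)/2}\lesssim(\Im\lambda)^{-d}.$$
So $(\lambda^2-4)^d\,\Gamma(\lambda)$ is bounded on the top and the sides of the rectangle, and on the circle $|\lambda-i|=1/2$.

Because of its period, $|\Gamma|\ge1$ somewhere on $|\lambda-i|=3/4$. Apply the two-constants theorem in the rectangle with the disc $|\lambda-i|\le1/2$ removed. It shows that $\sup|\Gamma|\gtrsim1$ on the bottom side. This proves \eqref{low} for large $R$.

Let $1/R\le\rho\le1/20$. By \eqref{bessel} and \eqref{low}, used with $\rho\le t\le2\rho$,
$$\int_{\rho\le|y|\le4\rho}g^s\gtrsim\mu\,\rho\,(\rho/R)^{(d-1)/2}\approx\rho^{(d+1)/2}.$$
H\"older's inequality then gives
$$\int_{\rho\le|y|\le4\rho}g^{sp_n}\gtrsim\rho^{\,d-p_n(d-1)/2}=1 .$$
Summing over dyadic $\rho$ yields $\log R\lesssim1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
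We pass from weights to a Hartogs domain, as in \cite{Si80} and \cite{Be93}. Let $c_j=(4^{-j},0,\dots,0)$ and $G_j=ic_j+4^{-j-2}G$ for $j\ge1$. By Lemma \ref{cone} and a dilation, there are $R_j\ge4^{j+1}$ and, for each $s$, smooth closed forms $f_j$ on $\C^d$ such that $\|f_j\|\le e^{R_j|y-c_j|}$ and
\begin{equation}\label{big}
\big\|ve^{-R_j|y-c_j|}\big\|_{L^{sp_n}(G_j)}\ge j\qquad\text{whenever }\dib v=f_j\text{ on }G_j .
\end{equation}

Let $\alpha_j$ be complex affine with $\Re\alpha_j=10R_j(y_1-4^{-j}/2)$. Let $\varphi$ be smooth and convex on $\R$, with $\varphi(t)=0$ for $t\le-1$ and $\varphi(t)=t$ for $t\ge1$. Put
$$\psi_j(y)=\varphi\Big(\sqrt{1+R_j^2|y-c_j|^2}+\Re\alpha_j\Big).$$
This function is smooth, convex and nonnegative. The argument of $\varphi$ is at least $1$ on $G_j$. On $G_i$ with $i>j$ it is at most $1-\frac78R_j4^{-j}<-1$, so $\psi_j=0$ there.

Choose integers $m_j$ growing so fast that $\Phi=\sum2\psi_j/m_j$ converges in $C^\infty_{\rm loc}$ and
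$$100\,\psi_j^2\le m_j,\qquad\sum_{i>j}2\psi_i/m_i\le1/m_j\qquad\text{on }G_j .$$
The $G_j$ shrink to $0$. So there is a smooth convex $\sigma$ with $\sigma(0)=0$, $\sigma'>0$ on $(0,\infty)$, $\sigma(1)\ge1$, and $\sigma(|z|^2)\le1/m_j$ on $G_j$. Set $\varrho=1-\Phi(y)-\sigma(|z|^2)$ and
$$\Om=\{(z,w)\in\C^d\times\C:\ |w|^2<\varrho(z)\}.$$
This domain is bounded, smooth and convex. It is strongly convex where $z\ne0$.

Let $sp_n\le p\le\infty$, and put $W_j=\varrho^{m_j/2+1/p}$ on $\{\varrho>0\}$. Integrating in $w$ gives $\|w^{m_j}v(z)\|_{L^p(\Om)}=\varkappa_j\|vW_j\|_p$, with $\varkappa_j>0$ independent of $v$. By our choices, $W_j\le e^{-\psi_j}$ everywhere and $W_j\gtrsim e^{-\psi_j}$ on $G_j$. So the smooth closed forms $\tilde f_j=w^{m_j}e^{\alpha_j}f_j$ satisfy $\|\tilde f_j\|_p\lesssim\varkappa_j$.

Suppose $\dib u=\tilde f_j$ on $\Om$. Then $u$ is holomorphic in $w$. Averaging $e^{-im_jt}u(z,e^{it}w)$ over $t$ gives a solution $w^{m_j}e^{\alpha_j}v(z)$ of no larger norm, and $\dib v=f_j$. By \eqref{big} and H\"older's inequality,
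$$\|u\|_p\gtrsim j\,\varkappa_j\gtrsim j\,\|\tilde f_j\|_p .$$
Thus no uniform estimate holds. By the open mapping theorem, some closed $L^p$ form has no $L^p$ solution.

Finally, suppose a solution kernel $\cK$ had $|\cK|$ bounded on $L^p$ for some $p\ge p_n$. Take $s=1$ and apply $\cK$ to each component of $\tilde f_j$. This gives $\ell^1$-valued solutions with $\|u\|_p\le C\|\tilde f_j\|_p$, contradicting the last display.
\end{proof}

\section{A general localization lemma}

It remains to prove the lemma used in Section 4. The proof is the standard averaging over F\o lner sets of an amenable group, here the triangular group, with polynomial bounds. We use the complex setting.

\begin{lemma}\label{loc}
There is $\kappa_0=\kappa_0(n)\geq1$ with the following property. Let $R\ge2$ and $1<r<\infty$. Let $k\ge0$ be a measurable kernel on $\Om\times\Om$ that vanishes outside $\cN(R)$. Then the $L^r$ operator norms satisfy
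$$\|k\|\le2\sup_U\|k\mathbf 1_{U\times U}\|,$$
where $U$ runs over the measurable sets with $U\times U\subset\cN(R^{\kappa_0})$.
\end{lemma}

\begin{proof}
Let $\mathbb G$ be the group of real upper triangular matrices of size $2n+1$ with positive diagonal. For $y\in\Om$ let $g_y\in\mathbb G$ be the matrix of the triangular affine map that takes the unit ball to the John ellipsoid of $y+E_y$. It depends continuously on $y$.

If $(z,\zeta)\in\cN(R)$, then by \eqref{F1} the entries of $h=g_\zeta^{-1}g_z$ and of $h^{-1}$ are at most $CR^2$ in modulus. Conversely, if these entries are at most $H$, then $(z,\zeta)\in\cN(CH)$.

Use the coordinates $x_i=\log g_{ii}$ and $u_{ij}=g_{ij}/g_{ii}$, $i<j$, on $\mathbb G$, and set $u_{jj}=1$. Left multiplication by $h$ acts by
$$x_i\mapsto x_i+\log h_{ii},\qquad u_{ij}\mapsto u_{ij}+\sum_{i<m\le j}\frac{h_{im}\,g_{mm}}{h_{ii}\,g_{ii}}\,u_{mj}.$$
This map preserves Lebesgue measure.

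Let $\Pi$ be the box $|x_i|\le\log S$, $|u_{ij}|\le S^{3(j-i)}$. On $\Pi$, our $h$ moves $x_i$ by at most $C\log R$, and $u_{ij}$ by at most $CR^4S^{3(j-i)-1}$. So for $S=R^{C}$ with $C$ large, $|\Pi\cap h\Pi|\ge|\Pi|/2$.

For $g\in\mathbb G$ put $U_g=\{y\in\Om:g\in g_y\Pi\}$. If $y,y'\in U_g$, then $g_y^{-1}g_{y'}\in\Pi\,\Pi^{-1}$. Hence $U_g\times U_g\subset\cN(R^{\kappa_0})$ for a suitable $\kappa_0$.

Each point lies in $U_g$ for a set of $g$ of measure $|\Pi|$. Each pair of $\cN(R)$ lies in $U_g\times U_g$ for a set of $g$ of measure at least $|\Pi|/2$. Let $M$ be the supremum in the statement and $r'$ the conjugate exponent. For $\varphi,\psi\ge0$, H\"older's inequality gives
$$\iint k(z,\zeta)\varphi(\zeta)\psi(z)\le\frac{2M}{|\Pi|}\int_{\mathbb G}\|\varphi\mathbf 1_{U_g}\|_r\|\psi\mathbf 1_{U_g}\|_{r'}\,dg\le2M\|\varphi\|_r\|\psi\|_{r'} .$$
This proves the lemma.
\end{proof}

\end{document}
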